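\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{notation}[lemma]{Notation}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Sp}{{\mathbb S}}
\newcommand{\ep}{\epsilon}
\newcommand{\pl}{\partial}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fg}{\mathfrak g}
\newcommand{\psum}{{\textstyle\sum'}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Op}{Op}

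\begin{document}

\title{The time of stability of a self-gravitating liquid ball}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider a three-dimensional body of incompressible, inviscid liquid with a free boundary, held together by its own gravity.
We prove that perturbations of the ball at rest which have size $\ep$ in $H^N$, and vorticity of size $\delta\le\ep$, stay smooth and of size $\ep$ for times of order $1/(\ep^2+\delta)$.
For irrotational flows this is the time-scale $1/\ep^2$, which Bieri, Miao, Shahshahani and Wu reached in two dimensions.
We also prove that this time-scale is optimal: there are irrotational perturbations whose $H^N$-norm grows by a factor $cT^{N+1/4}$ within the time $T/\ep^2$.
\end{abstract}

\maketitle

\section{Introduction}\label{SecIntro}

Much of the analysis of free-surface flows deals with small oscillations around an equilibrium, and asks how long they stay small.
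Energy estimates alone show that a perturbation of size $\ep$ survives for a time of order $1/\ep$, which is the time the quadratic terms need to act.
Going further requires more information.
On an unbounded surface this can be the decay of the waves by dispersion.
On a closed surface nothing decays, and the answer depends on the way in which the waves interact.

For the local theory of the free-boundary Euler equations we refer to Wu \cite{Wu99} and Lannes \cite{Lannes} in the irrotational case, and to \cite{ChrLin,Lindblad,CS,IPTT} in the presence of vorticity.
For three-dimensional irrotational gravity waves on an infinite ocean, dispersion leads to global solutions \cite{Wu11,GMS}, see also \cite{IPT}.
Ginsberg and Pusateri \cite{GP} allowed for a localized vorticity of size $\delta$ which vanishes at the surface, and obtained a lifespan of almost $1/\delta$.
For irrotational waves over a flat two-dimensional torus, extended lifespans are due to Zheng \cite{Zheng} in the gravity case.
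With surface tension they are due to Ionescu and Pusateri \cite{IP} and to Feola, Montalto and Murgante \cite{FMM}, who reach the time $1/\ep^2$.

The classical example of a closed free surface is that of a homogeneous liquid star, see \cite{Chandra}.
Its linear oscillations were computed by Kelvin \cite{Kelvin} in 1863.
A priori estimates and local well-posedness for the nonlinear problem were obtained by Lindblad and Nordgren \cite{LN} and Nordgren \cite{Nordgren}, and the tidal interaction of two such bodies was studied by Miao and Shahshahani \cite{MS}.
The work closest to the present one is that of Bieri, Miao, Shahshahani and Wu \cite{BMSW}.
They proved, with complex-analytic methods, that irrotational perturbations of a \emph{two-dimensional} self-gravitating disc remain of size $\ep$ for times of order $1/\ep^2$.
To our knowledge, no bound beyond $1/\ep$ has been available in the physical case of three dimensions, with or without vorticity.

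\medskip

In suitable units, the velocity $u$, the pressure $p$ and the domain $\Omega_t\subset\R^3$ of the liquid satisfy
\begin{equation}\label{euler}
\begin{cases}
\pl_t u+u\cdot\nabla u+\nabla p+\nabla\Phi=0,\quad \dv u=0 & \text{in }\Omega_t,\\
p=0 & \text{on }\pl\Omega_t,\\
\pl\Omega_t\text{ moves with the velocity }u,
\end{cases}
\end{equation}
with the Newtonian potential
\[
\Phi(t,x)=-\frac3{4\pi}\int_{\Omega_t}\frac{dx'}{|x-x'|}.
\]
The unit ball $B$, with $u=0$, $\nabla\Phi=x$ and $p=\frac12(1-|x|^2)$, is an equilibrium.
We write $\pl\Omega_t=\{(1+\zeta(t,y))y:\ y\in\Sp\}$, where $\Sp=\pl B$, and measure the distance from the equilibrium by
\[
\|(\zeta,u)\|_N=|\zeta|_{H^N(\Sp)}+|u|_{H^N(\Omega)}.
\]
A \emph{state} is a $C^\infty$ pair $(\zeta,u)$ with $\dv u=0$ and
\begin{equation}\label{normalization}
|\Omega|=|B|,\qquad \int_\Omega x\,dx=0,\qquad \int_\Omega u\,dx=0.
\end{equation}
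These conditions are preserved by \eqref{euler}, and can be arranged by a dilation and a Galilean transformation.
In the linearized problem, a spherical harmonic of degree $l$ oscillates with Kelvin's frequency
\begin{equation}\label{dispersion}
\omega_l=\sqrt{\frac{2l(l-1)}{2l+1}},\qquad l\ge2.
\end{equation}

Our starting point is the description of interacting gravity waves over a flat bottom given by Giannoulis \cite{Gia}.
There, the concavity of the dispersion function is used to exclude three-wave resonances, a fact which goes back to Phillips \cite{Phillips}.
As a consequence the leading amplitudes do not interact on the time-scale $1/\ep$.
The waves feel each other only at the next order, through cubic terms and through a non-oscillating mean field which they generate.
This is justified in \cite{Gia} up to times $O(1/\ep)$, by means of Lannes' energy estimate for the good unknowns.

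In the present article we use this picture to determine the time of stability of the liquid ball.
Let $N$ be a sufficiently large integer.
The absence of three-wave resonances gives a lower bound (Theorem \ref{ThmLower}): initial states with
\[
\|(\zeta,u)\|_N\le\ep,\qquad |\curl u|_{H^{N-1}}\le\delta\le\ep
\]
generate smooth solutions which obey the same bounds, up to a constant factor, for
\[
0\le t\le \frac{c}{\ep^2+\delta}.
\]
No symmetry is assumed, and the vorticity need not vanish at the surface.
The mean field gives the matching upper bound for $\delta=0$ (Theorem \ref{ThmUpper}): for every $T\ge1$ and all small $\ep$, some irrotational state of size $\ep$ reaches the size $cT^{N+1/4}\ep$ within the time $T/\ep^2$.

We fix the following conventions.

\begin{notation}\label{nota}
(1) $N\ge9$ is a fixed integer, $y$ is the variable in $\overline B$, and $|\cdot|_s$ is the $H^s$-norm on the set where a function is defined.
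We write $DV=(\pl_jV_i)_{ij}$.
The constants in $\lesssim$, $\approx$ and $O(\cdot)$ depend only on $N$, unless stated otherwise or indicated by a subscript.\\[.5em]
(2) For a function $b$ on $\Sp$, $b_l$ is its component of degree $l$, and $\Pi b=\sum_{l\ge2}b_l$.
The space $X^s$ consists of the complex-valued $b=\Pi b$ with
\[
|b|_s^2=\sum_{l\ge2}(l(l+1))^s|b_l|_0^2<\infty .
\]
Multilinearity and analyticity on $X^s$ are meant over $\R$.
The operators $\Lambda$, $\cK$, $\omega$ multiply $b_l$ by $l$, $3/(2l+1)$, $\omega_l$, respectively.
Thus $\omega^2=\Lambda(1-\cK)$, and $S(t)=\ee^{-\ii t\omega}$ is unitary on every $X^s$.\\[.5em]
(3) $P$ is the orthogonal projection of $L^2(B)^3$ onto the divergence-free fields tangent to $\Sp$.
It satisfies $|PV|_s\lesssim|\curl V|_{s-1}$ for $s\ge1$.
If $V=PV+\nabla\varphi$, where $\varphi$ has mean zero on $\Sp$, we put $\cT V=\varphi|_\Sp$.
Then $|\cT V|_{s+1/2}\lesssim|V|_s$ for $s\ge0$.\\[.5em]
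(4) $\cL_j$, $j=1,2,3$, is the Lie derivative along the rotation field $R_j=e_j\times y$.
It commutes with $\nabla$, $D$, $P$, the restriction to $\Sp$ and the operators in (2), and it annihilates $y$ and the identity matrix.
For a word $\gamma=(j_1,\dots,j_n)$ we put $\cL^\gamma=\cL_{j_1}\cdots\cL_{j_n}$.
Leibniz' rule reads
\[
\cL^\gamma(fg)=(\cL^\gamma f)g+f\cL^\gamma g+\psum\,\cL^\beta f\,\cL^{\beta'}g,
\]
where $\psum$ runs over the splittings of $\gamma$ into two non-empty complementary subwords.
\end{notation}

The dispersion relation \eqref{dispersion} enters through the following observation, whose argument is adapted from \cite[Remark 1.1]{Gia}.

\medskip

{\sc Remark \ref{SecIntro}.1.}\
With $n=2l+1\ge5$ we have $2\omega_l^2=k(n)$, where $k(n)=n-4+3/n$.
Since $k'\ge 22/25$ and $2kk''\le12/n^2<(k')^2$, the function $l\mapsto\omega_l$ is increasing and concave on $[2,\infty)$.
Hence $\omega_l+\omega_{l'}-\omega_{l+l'}$ increases in $l$ and in $l'$, and for $l,l'\ge2$ it is at least
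\[
2\omega_2-\omega_4=4/\sqrt5-\sqrt{8/3}>1/7 .
\]
As also $\omega_2>1/7$, we obtain for all choices of signs
\begin{equation}\label{nonres}
|\omega_{l_1}\pm\omega_{l_2}\pm\omega_{l_3}|>1/7,
\end{equation}
whenever each of $l_1,l_2,l_3\ge2$ is at most the sum of the other two.
These triangle inequalities replace the addition of wave vectors.
Indeed, by the Clebsch--Gordan rule, a rotation-invariant trilinear form vanishes on spherical harmonics whose degrees violate them.
\hfill$\square$

\medskip

Two obstacles stand between \eqref{nonres} and a long-time estimate.
First, the vorticity has frequency zero, so that \eqref{nonres} says nothing about it, and it is stretched by a velocity of size $\ep$.
Second, the equations are quasilinear, so that the normal form method of Shatah \cite{Shatah} loses derivatives.

The article is organized accordingly.
In Section \ref{SecMean} we parametrize $\Omega_t$ by a volume-preserving gradient map, that is, by Brenier's optimal transport map \cite{Brenier}.
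The liquid moves relative to these coordinates with a velocity of size $\ep^2+\delta$, which removes the first obstacle.
This is a version of the Lagrangian mean of Andrews and McIntyre \cite{AM}, and the use of optimal transport to define a mean flow was proposed by Gilbert and Vanneste \cite{GV}.
A different normal form for the vorticity equation appears in \cite{GP}.

In Section \ref{SecEnergy} we deal with the second obstacle.
We use the good unknowns of Alinhac \cite{Alinhac} and Lannes \cite{Lannes} and, following the principle of Hunter, Ifrim, Tataru and Wong \cite{HITW}, we correct the energy and leave the unknowns unchanged.
The cubic terms of highest order are cancelled by two explicit integrals, so that no paradifferential calculus on the sphere is needed.
Two computations are deferred to an Appendix.

In Section \ref{SecModulation} we derive the modulation equation and the mean flow of a rotating wave of degree three, by an averaging argument in the style of Schochet \cite{Schochet}.
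Section \ref{SecTime} contains the two main theorems.
The growth comes from very short waves which are sheared by this mean flow while they conserve their wave action, in the sense of Bretherton and Garrett \cite{BG}.
Growth of Sobolev norms caused by a transport field which the waves themselves generate was found by Langella, Maspero, Murgante and Terracina \cite{LMMT} for two-dimensional water waves with constant vorticity.

\section{Mean coordinates and expansion of the equations}\label{SecMean}

In this section we rewrite \eqref{euler} on the fixed ball and expand it around the equilibrium.
We begin with the coordinates.

\begin{lemma}\label{LemCoord}
Let $\zeta$ be smooth, with $|\zeta|_N$ small and $|\Omega|=|B|$.
Then there is a function $\theta$, small in $C^{2,1/2}(\overline B)$ and unique as such up to constants, for which
\[
\Xi(y)=y+\xi(y),\qquad \xi=\nabla\theta,
\]
is a volume-preserving diffeomorphism of $\overline B$ onto $\overline\Omega$.
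The field $\xi$ is smooth, depends smoothly on $t$ if $\zeta$ does, and satisfies $|\xi|_{N+1/2}\approx|\zeta|_N$.
\end{lemma}

\begin{proof}
Consider the equations
\[
\det(I+D\xi)=1+\lambda\quad\text{in }B,\qquad |\Xi|=1+\zeta(\Xi/|\Xi|)\quad\text{on }\Sp .
\]
They are given by a $C^1$ map of $(\theta,\lambda,\zeta)\in C^{2,1/2}/\R\times\R\times C^4$ into $C^{0,1/2}(\overline B)\times C^{1,1/2}(\Sp)$.
Its derivative in $(\theta,\lambda)$ at the origin is the isomorphism $(\Delta\theta-\lambda,\,y\cdot\nabla\theta|_\Sp)$, so the implicit function theorem applies.
The map $\Xi$ is $C^1$-close to the identity and sends $\Sp$ onto $\pl\Omega$.
It is therefore a diffeomorphism onto $\overline\Omega$, and comparing volumes gives $\lambda=0$.
Smoothness in $(t,y)$ follows from the Schauder theory for oblique derivative problems.

Now $\Delta\theta$ is at least quadratic in $D\xi$, and on $\Sp$ the difference $y\cdot\xi-\zeta(\Xi/|\Xi|)$ is at least quadratic in $\xi$.
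The estimate for the Neumann problem and Moser's inequalities yield
\[
|\xi|_{N+1/2}\lesssim|\zeta|_N+\big(|\zeta|_N+|\xi|_{C^1}\big)|\xi|_{N+1/2},
\]
and the last term is absorbed.
The reverse inequality follows by composing $|\Xi|-1$ with the inverse of the $H^N$-diffeomorphism $\Xi/|\Xi|$ of $\Sp$.
\end{proof}

For a small solution of \eqref{euler} we put
\[
M=I+D\xi,\qquad A=M^{-1},\qquad U=u\circ\Xi,\qquad G=(\nabla\Phi)\circ\Xi,
\]
and from now on $p$ stands for $p\circ\Xi$.
The matrices $M$ and $A$ are symmetric with determinant one, and $\dv(AV)=\tr(DV\,A)$ for every field $V$.
The \emph{mean velocity} and the material derivative are
\[
v=A(U-\pl_t\xi),\qquad \cD=\pl_t+v\cdot\nabla .
\]
Both $u$ and $\pl_t\Xi\circ\Xi^{-1}$ are divergence-free, and they have the same normal component on $\pl\Omega_t$.
Hence $v=Pv$.
The system \eqref{euler} becomes
\begin{equation}\label{mean}
\pl_t\xi+Mv=U,\qquad \cD U+G+A\nabla p=0,\qquad \tr(DU\,A)=0,\qquad p|_\Sp=0 .
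\end{equation}

We describe the waves by $b$ and the vorticity by $m$, where
\begin{gather*}
b=(1-\cK)^{1/2}\vartheta+\ii\Lambda^{1/2}\psi,\qquad \vartheta=\Pi(y\cdot\xi|_\Sp),\qquad\psi=\cT U,\\
m=P(MU).
\end{gather*}
By \eqref{normalization} we have $\int_B\xi=0$ and $\int_\Sp\psi\,y=\int_BU=0$.
Thus $\psi=\Pi\psi$ and $b=\Pi b$.
Since $\curl m=A(\curl u)\circ\Xi$, we also have
\begin{equation}\label{mcurl}
|m|_N\approx|\curl u|_{N-1}.
\end{equation}
Let $\theta_L$, $\varphi_L$, $\Phi_L$ be the harmonic functions in $B$ with boundary values $\Lambda^{-1}\vartheta$, $\psi$, $-\cK\vartheta$, respectively.
In general, the subscript $L$ will denote the part of a quantity which is linear in $b$.

\begin{proposition}\label{PropStatic}
Let $4\le s\le N$.
\begin{enumerate}
\item The fields $\xi,p,G\in H^{s+1/2}(B)$ and $U,v\in H^s(B)$ of a small state are given by analytic functions of $(b,m)$, defined near the origin of $X^s\times PH^s$.
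The fields $\xi$ and $G$ depend only on $\vartheta$.
The field $U\in H^s$ is linear in $(\psi,m)\in H^{s+1/2}\times PH^s$, with coefficients that are analytic in $\xi\in H^s$.
\item Up to terms of second order in $(b,m)$,
\[
\xi=\nabla\theta_L,\qquad U=\nabla\varphi_L+m,\qquad v=m,\qquad G=y+\nabla\theta_L+\nabla\Phi_L,
\]
$p$ does not depend on $m$, and $\cT(G+A\nabla p)=(1-\cK)\vartheta$.
\item Every small smooth $(b,m)$ comes from a state, and $\|(\zeta,u)\|_N\approx|b|_N+|m|_N$.
\end{enumerate}
\end{proposition}

\begin{proof}
The function $\theta$ solves $\det M=1$, $\Pi(y\cdot\xi|_\Sp)=\vartheta$, $\int_B\xi=0$.
The linearization
\[
\theta\mapsto\Big(\Delta\theta,\ \Pi(y\cdot\nabla\theta|_\Sp),\ \int_B\nabla\theta\Big)
\]
is an isomorphism of $H^{s+3/2}(B)/\R$ onto $H^{s-1/2}(B)\times\Pi H^s(\Sp)\times\R^3$.
As $H^{s-1/2}(B)$ is an algebra, the analytic inverse function theorem gives $\xi$.

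The field $U$ solves the linear system
\[
\dv U=\tr(DU(I-A)),\qquad PU=m-P(D\xi\,U),\qquad \cT U=\psi .
\]
The left-hand sides define an isomorphism of $H^s$ onto the product of $H^{s-1}$, $PH^s$ and the functions of mean zero in $H^{s+1/2}(\Sp)$.
Since $D\xi$ is symmetric, $\curl(D\xi\,V)=\sum_i\nabla V_i\times\nabla\xi_i$, and so
\begin{equation}\label{gain}
|P(D\xi\,V)|_s\lesssim|\xi|_s|V|_s .
\end{equation}
A Neumann series now gives $U$ with the stated properties.
Applying $P$ to the first equation of \eqref{mean} removes the gradient $\pl_t\xi$ and leaves
\begin{equation}\label{veq}
v+P(D\xi\,v)=m-P(D\xi\,U),
\end{equation}
which determines $v$ by \eqref{gain}.
The pressure solves
\[
\dv(A^2\nabla p)=-3-\tr\big((DU\,A)^2\big),\qquad p|_\Sp=0,
\]
and is given by a Neumann series in $H^{s+1/2}$.

For $G$ we extend $\xi$, by a bounded linear operator, to a field in $H^{s+1/2}(\R^3)$ supported in $\{|y|\le2\}$.
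We pull back the equation $\Delta\pl_i\Phi=3\pl_i1_\Omega$ by the extended map $\Xi$.
With $\mathcal Q=\nabla\Delta^{-1}\dv$ on $\R^3$, this gives
\[
\nabla G_i=\mathcal Q\Big(3\cdot1_B\,Ae_i+\big(I-(\det M)M^{-1}M^{-T}\big)\nabla G_i\Big).
\]
By the regularity theory for transmission problems, $\mathcal Q$ is bounded on $H^{s-1/2}(B)\oplus H^{s-1/2}(\R^3\setminus\overline B)$.
Another Neumann series, together with $|G|_{L^6}\lesssim|\nabla G|_{L^2}$, completes the proof of (1).

The first four statements of (2) can be read off from these equations.
For $G$ we use that $\nabla^2\Phi=I$ in the unperturbed ball, and that the first variation of $\Phi$ is the single layer potential $-\frac3{4\pi}\int_\Sp\vartheta(y')|y-y'|^{-1}dy'=\Phi_L$.
The source term for $p$ is quadratic in $U$, so its linear part does not involve $m$.
In $\Omega$, the sum of pressure and potential is harmonic up to quadratic terms.
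To first order, its boundary value is a constant plus $\vartheta+\Phi_L|_\Sp=(1-\cK)\vartheta$.
This proves (2).

If $(b,m)$ is smooth, then so are $\xi$ and $U$ by elliptic regularity, and $\Omega=\Xi(B)$, $u=U\circ\Xi^{-1}$ satisfy \eqref{normalization}.
The equivalence of norms follows from (1), Lemma \ref{LemCoord}, \eqref{mcurl} and $|U|_N\approx|u|_N$.
\end{proof}

\begin{corollary}\label{CorEvol}
Small solutions of \eqref{euler} satisfy
\begin{equation}\label{evol}
\pl_tb=-\ii\omega b+\cN(b,m),\qquad \cD\curl m=(\curl m)\cdot\nabla v,
\end{equation}
with $\cN=\cN^w+\cN^v$.
For $4\le s\le N$, the maps $\cN^w$ and $\cN^v$ are analytic near the origin of $X^s\times PH^s$, with values in $X^{s-1/2}$ and $X^{s-1}$, respectively, and
\begin{gather*}
|\cN^w|_{s-1/2}\lesssim(|b|_s+|m|_s)^2,\qquad |\cN^v|_{s-1}\lesssim(|b|_s+|m|_s)|v|_s,\\
|v|_s\lesssim|m|_s+|b|_s^2 .
\end{gather*}
\end{corollary}

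\begin{proof}
By \eqref{mean},
\[
\pl_t\vartheta=\Pi(y\cdot U)-\Pi(y\cdot D\xi\,v),\qquad
\pl_t\psi=-\Pi\cT(G+A\nabla p)-\Pi\cT(DU\,v).
\]
The terms containing $v$ make up $\cN^v$.
The other two have the linear parts $\Lambda\psi$ and $-(1-\cK)\vartheta$, and their nonlinear parts make up $\cN^w$.
The estimates follow from Proposition \ref{PropStatic}.
Differentiating the first equation of \eqref{mean} gives
\begin{equation}\label{DM}
\cD M=DU-M\,Dv .
\end{equation}
Hence $\cD(MU)+Dv^TMU=\nabla(\frac12|U|^2-p-\Phi\circ\Xi)$, and we take the curl.
\end{proof}

\section{Derivation of the energy estimate}\label{SecEnergy}

Throughout this section we consider a smooth solution on a time interval on which
\begin{equation}\label{boot}
|b|_N\le\ep,\qquad |m|_N\le\delta\le\ep,
\end{equation}
with $\ep$ small, and we put $\nu=\ep^2+\delta$.
Then $|v|_N\lesssim\nu$.
Our aim is an energy of size $\ep^2$ whose time derivative is $O(\ep^2\nu)$.

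We first describe the cubic terms to which \eqref{nonres} can be applied directly.
A real trilinear form $\cC$ is called \emph{removable} if it is invariant under rotations and bounded on $X^{N-1/2}\times X^{N-1/2}\times X^N$.
For functions of time we write $f\simeq g$ if
\[
f-g=\cC(b,b,b)+O(\ep^2\nu)
\]
with a removable form $\cC$ that does not depend on the solution.
We also fix a real, odd function $\rho\in L^1(\R)$ with
\begin{equation}\label{kernel}
\int_\R\rho(s)\ee^{\ii\eta s}\,ds=\frac1{\ii\eta}\qquad\text{for }|\eta|\ge1/7 .
\end{equation}
Such a function exists, because multiplying $1/(\ii\eta)$ by an even cut-off that vanishes near $\eta=0$ produces an element of $H^1(\R)$.

\begin{lemma}\label{LemNF}
If $f\simeq0$, then $f=\frac d{dt}E_\ast+O(\ep^2\nu)$ for a function $E_\ast=O(\ep^3)$.
\end{lemma}

\begin{proof}
Let $\cC$ be the removable form in question.
For dyadic $\lambda$, let $\Pi_\lambda$ and $\Pi^\lambda$ be the projections onto the degrees $\lambda\le l<2\lambda$ and $l\ge\lambda/2$, respectively.
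By the triangle inequalities, $|\cC(b^1,b^2,\Pi_\lambda b^3)|$ is bounded by a constant times
\[
\big(|\Pi^\lambda b^1|_{N-1/2}|b^2|_N+|b^1|_N|\Pi^\lambda b^2|_{N-1/2}\big)\,\lambda^{1/2}|\Pi_\lambda b^3|_{N-1/2}.
\]
Since $\sum_\lambda\lambda|\Pi^\lambda b|^2_{N-1/2}\lesssim|b|_N^2$, we can sum over $\lambda$ by the Cauchy--Schwarz inequality.
Thus $\cC$ is bounded when \emph{any} one of its arguments is in $X^{N-1/2}$ and the other two are in $X^N$.
The same is then true of
\[
\cB(b^1,b^2,b^3)=\int_\R\rho(s)\,\cC\big(S(s)b^1,S(s)b^2,S(s)b^3\big)\,ds .
\]
We abbreviate $\cC(b)=\cC(b,b,b)$, and likewise for $\cB$.

Let $b_<$ be the part of $b$ of degree at most $\ep^{-2}$.
By Remark \ref{SecIntro}.1, $\cC(S(s)b_<)$ is a trigonometric polynomial in $s$ without frequencies in $[-1/7,1/7]$.
Therefore \eqref{kernel} gives $\frac d{ds}\cB(S(s)b_<)|_{s=0}=\cC(b_<)$.
Corollary \ref{CorEvol} yields
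\[
|b-b_<|_{N-1/2}\lesssim\ep^2,\qquad |(\pl_t+\ii\omega)b_<|_{N-1/2}\lesssim\ep^2+\ep^{-1}\ep\nu\lesssim\nu .
\]
Hence $\frac d{dt}\cB(b_<)=\cC(b)+O(\ep^2\nu)$, and we take $E_\ast=\cB(b_<)$.
\end{proof}

Next we differentiate the equations.
Let $\Gamma=-A\nabla p$ and $\fa=-y\cdot\nabla p$, so that $\fa=1+O(\ep)$ on $\Sp$.
For a word $\gamma$ of length $N$ we introduce the good unknowns
\begin{gather*}
Z=\cL^\gamma\xi,\qquad \sigma=y\cdot AZ|_\Sp,\qquad \pi=\cL^\gamma p+Z\cdot\Gamma,\\
w=\cL^\gamma U-DU\,AZ,\qquad \fg=\cL^\gamma G-DG\,AZ .
\end{gather*}
We attach the index $\gamma$ when it is needed.
All five quantities are $O(\ep)$ in $L^2$, and differ from their linear parts by $O(\nu)$.
By Proposition \ref{PropStatic},
\begin{equation}\label{linparts}
\sigma_L=\cL^\gamma\vartheta,\qquad w_L=\nabla\cL^\gamma\varphi_L,\qquad \fg_L=\nabla\cL^\gamma\Phi_L .
\end{equation}
The following two lemmas are proved in the Appendix.

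\begin{lemma}\label{LemTop}
With remainders measured in $L^2$, we have
\begin{align}
&\cD w+A\nabla\pi=-DU\,Aw-\fg+F+O(\ep\nu),\qquad \dv(Aw)=f&&\text{in }B,\label{top1}\\
&\cD\sigma=y\cdot Aw+O(\ep\nu),\qquad \pi=\fa\sigma&&\text{on }\Sp,\label{top2}\\
&\cD Z=w+O(\nu),\qquad \dv(AZ)=O(\ep^2)&&\text{in }B.\label{top3}
\end{align}
The linear maps $Z_L,\pi_L,\fg_L$ are bounded from $X^{N-1/2}$ to $L^2(B)$.
Up to $O(\ep\nu)$,
\[
F=F_2,\qquad\fg=\fg_L+\fg_2,\qquad f=f_2,\qquad w=w_L+\cL^\gamma m+w_2,
\]
where $F_2,\fg_2,f_2,w_2$ are the values at $(b,b)$ of bounded bilinear maps from $X^{N-1/2}\times X^N$ to $L^2(B)$.
For $F_2$ and $\fg_2$ these maps are bounded on $X^{N-1/2}\times X^{N-1/2}$.
\end{lemma}

We write the words of length $N$ as $j\alpha$, where $j$ is the first letter.
By a \emph{coefficient} we mean a symmetric matrix $c_{jk}[b]$ of functions on $B$ which is linear in $b$, transforms as a tensor under rotations, and satisfies $|c[b]|_{s-1}\lesssim|b|_s$ for $5\le s\le N$.
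For any quantity $c$ that is linear in $b$ we put $\dot c[b]=c[-\ii\omega b]$.
By Corollary \ref{CorEvol}, coefficients satisfy $\cD c=\dot c+O(\ep^2)$ in $L^\infty$.

\begin{lemma}\label{LemRellich}
There is a coefficient $d$ such that
\[
-\sum_\gamma\int_Bw_{\gamma,L}\cdot(\nabla^2\varphi_L)\,w_{\gamma,L}\simeq\sum_{\alpha,j,k}\int_Bd_{jk}\,w_{j\alpha,L}\cdot w_{k\alpha,L}.
\]
\end{lemma}

We can now prove the estimate on which the lower bound rests.

\begin{proposition}\label{PropEnergy}
If \eqref{boot} holds on $[0,t]$, then
\[
|b(t)|_N^2\lesssim|b(0)|_N^2+|m(0)|_N^2+\ep^3+\ep^2\nu t,\qquad |m(t)|_N\lesssim\ee^{C\nu t}|m(0)|_N .
\]
\end{proposition}

\begin{proof}
Since $v$ is divergence-free and tangent to $\Sp$, the second equation of \eqref{evol} gives $\frac d{dt}|\curl m|^2_{N-1}\lesssim|v|_N|\curl m|^2_{N-1}$.
This proves the bound for $m$.
The same equation shows that $|\pl_tm|_{N-1}\lesssim\ep^2$.

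The cubic forms below arise by complete contraction of tensor indices, so they are all invariant under rotations.
Only their bounds have to be checked.
We shall use $\frac d{dt}\int_Bg=\int_B\cD g$ and $\frac d{dt}\int_\Sp g=\int_\Sp\cD g+O(\nu)\int_\Sp|g|$.

\emph{The basic energy.}
Let
\[
E_0=\frac12\sum_\gamma\Big(\int_B|w|^2+\int_\Sp\fa\sigma^2-\int_\Sp\sigma_L\cK\sigma_L\Big).
\]
We insert \eqref{top1}, \eqref{top2} and integrate $w\cdot A\nabla\pi$ by parts.
The boundary term cancels against $\int_\Sp\fa\sigma\cD\sigma$, and there remains
\begin{align*}
\frac{dE_0}{dt}={}&\sum_\gamma\int_B(\pi f+F\cdot w)-\sum_\gamma\Big(\int_B\fg\cdot w+\int_\Sp\cK\sigma_L\,\pl_t\sigma_L\Big)\\
&+\sum_\gamma\Big(\frac12\int_\Sp(\cD\fa)\sigma^2-\int_Bw\cdot DU\,Aw\Big)+O(\ep^2\nu).
\end{align*}
The cubic part of the first sum is $\sum\int_B(\pi_Lf_2+F_2\cdot w_L)$, which is removable by Lemma \ref{LemTop}.

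In the second sum, $\int_B\fg_L\cdot\cL^\gamma m=0$ because $\fg_L$ is a gradient.
The contributions of $\fg_2\cdot w_L$ and $\fg_L\cdot w_2$ are removable.
By \eqref{linparts}, $\int_B\fg_L\cdot w_L=-\int_\Sp\cK\sigma_L\,\cL^\gamma\Lambda\psi$.
What is left of the second sum is therefore
\[
\sum_\gamma\int_\Sp\cK\sigma_L\,\cL^\gamma(\pl_t\vartheta-\Lambda\psi)=\sum_\gamma\int_\Sp\cK\sigma_L\,\cL^\gamma(1-\cK)^{-1/2}\operatorname{Re}\cN .
\]
As $\cK$ gains one derivative, this pairing is bounded by $|b|_N|\cN|_{N-1}$.
By Corollary \ref{CorEvol}, $\cN=\cN_2(b,b)+O(\ep\nu)$ in $X^{N-1}$, where $\cN_2$ comes from $\cN^w$ and maps $X^{N-1/2}\times X^{N-1/2}$ to $X^{N-1}$.
So the second sum is $\simeq0$ as well.

For the third sum, the chain rule and Proposition \ref{PropStatic} with $s=N-1$ give $\cD\fa=\dot\fa_L+O(\ep^2)$ in $L^\infty(\Sp)$.
Moreover $DU\,A=\nabla^2\varphi_L+O(\nu)$ in $L^\infty(B)$.
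The matrix $\tilde d_{jk}=\frac12\dot\fa_L\delta_{jk}$ is a coefficient.
With the abbreviations
\[
\mathcal I(c)=\sum_{\alpha,j,k}\int_Bc_{jk}\,w_{j\alpha,L}\cdot w_{k\alpha,L},\qquad
\tilde{\mathcal I}(c)=\sum_{\alpha,j,k}\int_\Sp c_{jk}\,\sigma_{j\alpha,L}\,\sigma_{k\alpha,L},
\]
Lemma \ref{LemRellich} yields
\begin{equation}\label{dE0}
\frac{dE_0}{dt}\simeq\mathcal I(d)+\tilde{\mathcal I}(\tilde d).
\end{equation}

\emph{The two corrections.}
For coefficients $c$ and $\kappa$ we define
\begin{align*}
E_1&=\frac12\sum_{\alpha,j,k}\Big(\int_Bc_{jk}\,w_{j\alpha}\cdot w_{k\alpha}+\int_\Sp c_{jk}\,\fa\,\sigma_{j\alpha}\sigma_{k\alpha}\Big),\\
E_2&=\sum_{\alpha,j,k}\int_B\kappa_{jk}\,Z_{j\alpha}\cdot w_{k\alpha}.
\end{align*}
Both are $O(\ep^3)$.
In their derivatives, the terms $F$, $f$, $DU\,Aw$ and $\cD\fa$ contribute only $O(\ep^4)$.
In the derivative of $E_1$ the boundary terms containing $y\cdot Aw$ cancel as before, since $c$ is symmetric.
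For $E_2$ we use \eqref{top3} when integrating $Z\cdot A\nabla\pi$ by parts.
Up to $O(\ep^2\nu)$ we find
\begin{align*}
\frac{dE_1}{dt}&=\frac12\mathcal I(\dot c)+\frac12\tilde{\mathcal I}(\dot c)+\sum\int_B\big(\pi_{j\alpha}\nabla c_{jk}-c_{jk}\fg_{j\alpha}\big)\cdot w_{k\alpha},\\
\frac{dE_2}{dt}&=\mathcal I(\kappa)-\tilde{\mathcal I}(\kappa)+\sum\int_BZ_{j\alpha}\cdot\big(\dot\kappa_{jk}w_{k\alpha}+\pi_{k\alpha}\nabla\kappa_{jk}-\kappa_{jk}\fg_{k\alpha}\big).
\end{align*}
In the two sums we may replace every factor by its linear part.
The resulting forms are removable: $Z_L,\pi_L,\fg_L$ are controlled in $L^2$, and $c,\nabla c,\kappa,\dot\kappa,\nabla\kappa$ in $L^\infty$, by $|b|_{N-1/2}$.

We now choose
\[
c[b]=-(d+\tilde d)[\ii\omega^{-1}b],\qquad \kappa=\tfrac12(\tilde d-d).
\]
Then $\dot c=-(d+\tilde d)$, so that $d+\frac12\dot c+\kappa=0$ and $\tilde d+\frac12\dot c-\kappa=0$.
Together with \eqref{dE0} this gives $\frac d{dt}(E_0+E_1+E_2)\simeq0$.
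By Lemma \ref{LemNF},
\[
E_0(t)=E_0(0)+O(\ep^3+\ep^2\nu t).
\]
Finally, $w_L$ is orthogonal to $\cL^\gamma m$, and $\sum_\gamma|\cL^\gamma b|_0^2=|b|_N^2$.
Hence
\[
E_0=\frac12|b|_N^2+\frac12\sum_\gamma|\cL^\gamma m|_0^2+O(\ep^3),
\]
and the bound for $b$ follows.
\end{proof}

\section{The modulation equation and the mean flow of a rotating wave}\label{SecModulation}

From here on, except in the proof of Theorem \ref{ThmLower}, the flow is irrotational, that is, $m=0$.
Then \eqref{evol} is a closed equation for $b$.
We follow on the time-scale $\tau=\ep^2t$ the solution which starts from a single harmonic.
Let $Y$ be the positive multiple of $(y_1+\ii y_2)^3$ with $|Y|_N=1$ on $\Sp$.

\begin{proposition}\label{PropDrift}
Let $\mu,T,K'>0$.
Suppose that for a sequence $\ep\to0$ the irrotational solutions with $b(0)=\ep\mu Y$ exist on $[0,T/\ep^2]$ and satisfy $|b|_N\le K'\ep$ there.
Then along a subsequence, uniformly on this interval,
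\begin{equation}\label{drift}
v=\ep^2\kappa_0\,(y_1^2+y_2^2)\,e_3\times y+o(\ep^2)\qquad\text{in }C^2(\overline B),
\end{equation}
where $\kappa_0>0$ depends only on $\mu$ and $N$.
\end{proposition}

\begin{proof}
In this proof the constants may depend on $K'$ and $T$.

\emph{The modulation equation.}
Let $\cN_2$ and $\cN_3$ be the quadratic and cubic parts of $\cN(\cdot,0)$.
They commute with rotations.
By Remark \ref{SecIntro}.1 and \eqref{kernel}, the quadratic map
\[
Q(b)=-\int_\R\rho(s)\,S(-s)\,\cN_2(S(s)b)\,ds
\]
satisfies $\ii\omega Q(b)+Q'(b)(-\ii\omega b)=-\cN_2(b)$.
Like $\cN_2$, it maps $X^s$ to $X^{s-1}$.
The cubic map $\cR(b)=\cN_3(b)+Q'(b)\cN_2(b)$ sends $X^s$ to $X^{s-2}$ for $5\le s\le N$.
The amplitude $a_\ep(\tau)=\ep^{-1}S(-t)(b+Q(b))(t)$ is bounded in $X^{N-1}$ and satisfies
\[
\pl_\tau a_\ep=S(-\tau/\ep^2)\,\cR\big(S(\tau/\ep^2)a_\ep\big)+O(\ep)\qquad\text{in }X^{N-3}.
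\]
By the Arzel\`a--Ascoli theorem, a subsequence converges in $C([0,T];X^{N-2})$ to a function $a$, which is bounded in $X^{N-1}$.
To pass to the limit in the integrated equation, we approximate $a$ by step functions whose values are finite sums of spherical harmonics.
For such values the integrand is a trigonometric polynomial in $\tau/\ep^2$.
We obtain
\begin{equation}\label{modulation}
\pl_\tau a=\overline\cR(a),\qquad \overline\cR(a)=\lim_{s_0\to\infty}\frac1{s_0}\int_0^{s_0}S(-s)\cR(S(s)a)\,ds,\qquad a(0)=\mu Y.
\end{equation}

\emph{Its solution.}
The antilinear map $(\mathcal Jb)(y)=\overline{b(y_1,-y_2,y_3)}$ represents time reversal combined with a reflection.
It therefore anticommutes with $\cN_2$ and $\cN_3$, and $\mathcal JS(s)=S(-s)\mathcal J$.
Since $\rho$ is odd, $\mathcal J$ commutes with $Q$, and so it anticommutes with $\overline\cR$.
It fixes the standard spherical harmonics $Y_l^n$, $|n|\le l$, of which $Y$ is one up to a real factor.

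For $z\in\mathbb C$, the function $\cR(zY)$ contains only degrees $l\le9$, and $\omega_9<3\omega_3$.
Hence only the part of degree three of the term in $|z|^2z$ survives the averaging.
Rotations about $e_3$ show that this part is a multiple of $Y$, and $\mathcal J$ shows that the factor is imaginary.
Thus
\[
\overline\cR(zY)=\ii\beta_0|z|^2zY,\qquad\beta_0\in\R .
\]

The derivative of $\overline\cR$ at $zY$ links the degrees $l$ and $l'$ only if
\[
|l-l'|\le6\qquad\text{and}\qquad \omega_{l'}=\pm\omega_l+j\omega_3\ \text{ for some } j\in\{-2,0,2\}.
\]
Here $j$ labels the factors $\bar z^2,|z|^2,z^2$, and the signs $+$ and $-$ belong to the complex-linear and the antilinear part.
Since $\omega_l\to\infty$ and $\omega_{l+6}-\omega_l\to0$, all cases except $(+,0)$ allow only finitely many pairs $(l,l')$, and contribute a bounded operator on $X^4$.
The case $(+,0)$ contributes a complex-linear operator which preserves the degree, commutes with the rotations about $e_3$ and anticommutes with $\mathcal J$.
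It is therefore diagonal in the basis $Y_l^n$, with imaginary eigenvalues.

We write $a=zY+r$ with $r$ orthogonal to $Y$ and $\ii Y$.
Then \eqref{modulation} and the interpolation inequality $|r|_6^2\le|r|_4|r|_8$ give
\[
\frac d{d\tau}|r|_4^2\lesssim|r|_4^2+|r|_4|r|_6^2\lesssim|r|_4^2,
\]
because $N-1\ge8$.
Hence $r=0$ and $\pl_\tau z=\ii\beta_0|z|^2z$, so that $|z|=\mu$.

\emph{The mean flow.}
We have shown that $b=\ep W+o(\ep)$ in $X^4$, where $W=z(\ep^2t)\ee^{-\ii\omega_3t}Y$ is a harmonic polynomial.
To leading order, $\theta_L$ and $\varphi_L$ are therefore fixed positive multiples of $\ep\operatorname{Re}W$ and $\ep\operatorname{Im}W$.
By \eqref{veq}, $v=-P(\nabla^2\theta_L\nabla\varphi_L)+O(\ep^3)$ in $H^4(B)\subset C^2(\overline B)$.
Up to a gradient,
\[
-\nabla^2(\operatorname{Re}W)\,\nabla(\operatorname{Im}W)=\tfrac12\mu^2\operatorname{Im}\big(\nabla^2Y\,\nabla\overline Y\big).
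\]
For the polynomial $(y_1+\ii y_2)^3$, the imaginary part on the right equals $36(y_1^2+y_2^2)\,e_3\times y$.
This field is fixed by $P$, and \eqref{drift} follows.
\end{proof}

\section{Lower and upper bounds for the time of stability}\label{SecTime}

The only fact about the Cauchy problem that we take from the literature is the local theory.
Well-posedness of \eqref{euler} in Sobolev spaces is due to Nordgren \cite{Nordgren}, by the method of \cite{CS}.
We use it together with the usual propagation of higher regularity, for which see \cite{ChrLin,IPTT}; self-gravitation enters there only as a force of lower order.
We state it in the form we need, with $\mathbf n$ the outer unit normal.

\begin{theorem}\label{ThmLocal}
There is an integer $N_0$ with the following property.
A state with $|\zeta|_{C^1}<1/2$ whose pressure satisfies $-\pl_{\mathbf n}p>0$ on $\pl\Omega$ generates a unique smooth solution of \eqref{euler}, locally in time.
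This solution can be continued as long as $\|(\zeta,u)\|_{N_0}$ stays bounded, $|\zeta|_{C^1}\le1/4$, and $-\pl_{\mathbf n}p$ has a positive lower bound.
\end{theorem}

From now on $N\ge\max\{N_0,9\}$.
Since $\fa=1+O(\|(\zeta,u)\|_N)$ on $\Sp$, a solution can be continued as long as $\|(\zeta,u)\|_N$ is small.

Consider an initial state with $\|(\zeta,u)\|_N\le\ep$ and $|\curl u|_{N-1}\le\delta\le\ep$.
By Proposition \ref{PropStatic}(3) and \eqref{mcurl}, $|b(0)|_N\lesssim\ep$ and $|m(0)|_N\lesssim\delta$.
Let $C_1\ge1$.
As long as $|b|_N\le C_1\ep$ and $|m|_N\le C_1\delta$, Proposition \ref{PropEnergy} gives
\[
|b(t)|_N^2\le C\ep^2\big(1+C_1^3\ep+C_1^4(\ep^2+\delta)t\big),\qquad |m(t)|_N\le C\delta\,\ee^{CC_1^2(\ep^2+\delta)t},
\]
with $C$ independent of $C_1$.
We choose $C_1$ large in terms of $C$, and then $\ep$ and $(\ep^2+\delta)t$ small in terms of $C_1$.
The two assumed bounds are then improved by a factor $1/2$.
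By continuity and Theorem \ref{ThmLocal}, we have proved our first main result.

\begin{theorem}\label{ThmLower}
Let $N\ge\max\{N_0,9\}$.
There are $\ep_0,c,C>0$ such that for $0<\ep\le\ep_0$ and $0\le\delta\le\ep$ every initial state with
\[
\|(\zeta,u)\|_N\le\ep,\qquad |\curl u|_{H^{N-1}(\Omega)}\le\delta
\]
generates a smooth solution of \eqref{euler} on the interval $0\le t\le c/(\ep^2+\delta)$.
On this interval,
\[
\|(\zeta,u)(t)\|_N\le C\ep,\qquad |\curl u(t)|_{H^{N-1}(\Omega_t)}\le C\delta .
\]
\end{theorem}

We turn to the upper bound, for which we need the conservation of wave action at high frequencies.
For a real symbol $q(y,k)$ on $T^*\Sp\setminus0$ which is even and homogeneous in $k$, let $\Op(q)$ be a real, symmetric pseudodifferential operator with principal symbol $q$, chosen linearly in $q$.
We write $\langle\cdot,\cdot\rangle$ for the scalar product of $L^2(\Sp)$, and $n_s(\sigma,\phi)^2=|\sigma|_s^2+|\phi|_{s+1/2}^2$.

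\begin{lemma}\label{LemAction}
Let $\mathcal G(t)$ and $\mathcal A(t)$ be real classical pseudodifferential operators on $\Sp$ of orders $1$ and $0$, smooth in $t\in[0,t_1]$, with positive even principal symbols $\mathsf g$ and $\mathsf a$.
Put $\mathsf r=\sqrt{\mathsf a/\mathsf g}$.
Let $q$ be a symbol of degree $2s+1/2$ that does not depend on $t$, and let
\[
I_q=\langle\Op(q\mathsf r)\sigma,\sigma\rangle+\langle\Op(q/\mathsf r)\phi,\phi\rangle+\langle\Op(q\,\pl_t\mathsf r/\mathsf a)\sigma,\phi\rangle .
\]
Then smooth real solutions of $\pl_t\sigma=\mathcal G\phi+f^1$, $\pl_t\phi=-\mathcal A\sigma+f^2$ satisfy
\[
\Big|\frac{dI_q}{dt}\Big|\le C\,n_{s-1/4}(\sigma,\phi)^2+C\,n_s(\sigma,\phi)\,n_s(f^1,f^2),
\]
where $C$ depends on $\mathcal G$, $\mathcal A$ and $q$.
The last term of $I_q$ is bounded by $Cn_{s-1/4}(\sigma,\phi)^2$.
\end{lemma}

\begin{proof}
The three symbols in $I_q$ have the degrees $2s$, $2s+1$ and $2s$.
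This gives the last statement and the bound for the terms containing $f^1,f^2$.
The remaining terms of $dI_q/dt$ are forms in $(\sigma,\sigma)$, $(\phi,\phi)$ and $(\sigma,\phi)$, of orders $2s$, $2s+1$ and $2s+1$.
Their principal symbols are
\[
q\,\pl_t\mathsf r-q\,\pl_t\mathsf r,\qquad -\frac{q\,\pl_t\mathsf r}{\mathsf r^2}+\frac{q\,\mathsf g\,\pl_t\mathsf r}{\mathsf a},\qquad 2q\mathsf r\mathsf g-\frac{2q\mathsf a}{\mathsf r}.
\]
All three vanish, so each order drops by one.
\end{proof}

Fix $T\ge1$ and $K>0$, and make the following assumption for a sequence $\ep\to0$.
\begin{quote}
(H)\ \ Every irrotational solution with $\|(\zeta,u)(0)\|_N\le\ep$ satisfies $\|(\zeta,u)(t)\|_N\le K\ep$ at all times $t\le t_1=T/\ep^2$ at which it exists.
\end{quote}
We shall show that $K\gtrsim T^{N+1/4}$.
By Theorem \ref{ThmLocal} and Proposition \ref{PropStatic}(3), there is $\mu>0$, depending only on $N$, such that smooth data with $|b(0)|_N\le2\mu\ep$ and $m=0$ generate solutions on all of $[0,t_1]$, with $|b|_N\lesssim K\ep$.

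\medskip

\emph{The shear.}
Let $b$ be the solution with $b(0)=\ep\mu Y$.
Let $\chi_t$ be the flow on $\Sp$ of its mean velocity $v$, and let $J_t$ be the Jacobian of $\chi_t$.
For a covector $k$ we put $|k|_{(t)}=|D\chi_t^{-T}k|$.
By Proposition \ref{PropDrift}, along a subsequence $\chi_{\tau/\ep^2}$ converges in $C^1$, uniformly for $\tau\le T$, to the map which turns each circle of latitude by the angle $\kappa_0\tau(y_1^2+y_2^2)$.
This map preserves area.
At latitude $45^\circ$ it stretches the differential of the longitude by the factor $(1+\kappa_0^2T^2/2)^{1/2}$.

We now \emph{fix} an $\ep$ in this subsequence which is small in terms of $K$ and $T$.
Then $1/2\le J_t\le2$ and $|k|_{(t)}\lesssim T|k|$.
Moreover, there are a number $R\gtrsim T$ and smooth real functions $h$, $f_0$ on $\Sp$, with $|f_0|_0=1$, such that
\begin{equation}\label{phase}
1/2\le|dh|\le2,\qquad R/2\le|dh|_{(t_1)}\le2R\qquad\text{on the support of }f_0 .
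\end{equation}

\emph{The linearized equations.}
A smooth variation $b'$ of $b(t)$, with components $\vartheta',\psi'$, induces variations $\xi',U',v'$ through the derivatives of the maps of Proposition \ref{PropStatic}.
The variation of $u$ at a fixed point of space is the gradient of a harmonic function $\varphi'$, and $(\nabla\varphi')\circ\Xi=U'-DU\,A\xi'$.
On $\Sp$ we put $\hat\sigma=y\cdot A\xi'$ and $\hat\phi=\varphi'\circ\Xi$, the latter modulo constants.
Proposition \ref{PropStatic} gives
\begin{equation}\label{compare}
n_s(\hat\sigma-\vartheta',\hat\phi-\psi')\lesssim K\ep\,|b'|_s,\qquad 4\le s\le6 .
\end{equation}
In particular $n_s(\hat\sigma,\hat\phi)\approx|b'|_s$.
In these unknowns the linearization of \eqref{evol} takes the classical form
\[
\pl_t\hat\sigma+\dv_\Sp(\hat\sigma v)=|Ay|\,(\pl_{\mathbf n}\varphi')\circ\Xi,\qquad \cD\hat\phi=-\fa\hat\sigma-\Phi'\circ\Xi,
\]
where the variation $\Phi'$ of $\Phi$ is the single layer potential of the normal displacement.
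The first equation is the normal component of \eqref{DAZ} below, with the variation in place of $\cL^\gamma$.
In that case the sum $\psum$ is absent and $A\xi'$ is divergence-free.
The second equation is the variation of Bernoulli's law, in which the pressure varies by $\fa\hat\sigma$ on the boundary.

We pass to $\sigma=J_t\,\hat\sigma\circ\chi_t$ and $\phi=\hat\phi\circ\chi_t$, normalized to mean zero.
The linearized equations become $\pl_t\sigma=\mathcal G\phi$, $\pl_t\phi=-\mathcal A\sigma$.
The Dirichlet--Neumann operator of a smooth domain is a classical pseudodifferential operator whose principal symbol is the length of the covector, and the single layer potential has order $-1$, see \cite[Ch.~7, \S11]{Taylor}.
Hence Lemma \ref{LemAction} applies, with
\begin{equation}\label{symbols}
\mathsf a\approx1,\qquad \mathsf g\approx|k|_{(t)} .
\end{equation}

\emph{The short waves.}
For large $\lambda$, let $b^\lambda$ be the solution with
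\[
b^\lambda(0)=b(0)+\mu\ep(2\lambda)^{-N}\,\Pi(f_0\cos\lambda h).
\]
By \eqref{phase}, $|b^\lambda(0)|_N\le2\mu\ep$.
So $b^\lambda$ exists on $[0,t_1]$, and the difference $b'=b^\lambda-b$ satisfies
\begin{equation}\label{topbound}
|b'(t)|_N\lesssim K\ep .
\end{equation}
It solves the linearized equation up to a remainder of size $O(|b'|_{s+1}^2)$ in $X^s$.
The corresponding pair $(\sigma,\phi)$ therefore solves the system of Lemma \ref{LemAction} with
\[
n_s(f^1,f^2)\lesssim_\ep|b'|_{s+1}^2,\qquad n_s(\sigma,\phi)\approx_\ep|b'|_s,\qquad 4\le s\le6 .
\]
Here and below the subscript $\ep$ allows for dependence on everything except $\lambda$ and $t$.

First take $s=4$ and $q=|k|^{17/2}$.
By G\aa rding's inequality, $I_q$ plus a large multiple of $n_3(\sigma,\phi)^2$ is equivalent to $n_4(\sigma,\phi)^2$.
Since $|b'|_5^2\le|b'|_4|b'|_6\lesssim_\ep|b'|_4$, Lemma \ref{LemAction} and Gronwall's inequality give $|b'(t)|_4\lesssim_\ep\lambda^{4-N}$.
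Interpolating with \eqref{topbound}, we get
\begin{equation}\label{scale}
|b'(t)|_s\lesssim_\ep\lambda^{s-N},\qquad 4\le s\le N .
\end{equation}

Next take $s\in\{5,6\}$ and $q=|k|_{(t_1)}^{2s+1/2}$.
By \eqref{scale} and $N\ge9$, Lemma \ref{LemAction} yields
\[
I_q(t_1)=I_q(0)+O_\ep\big(\lambda^{2(s-N)-1/2}\big).
\]
We evaluate both sides as $\lambda\to\infty$.
At time $t_1$, by \eqref{symbols}, the symbols $q\mathsf r$ and $q/\mathsf r$ are comparable to $|k|_{(t_1)}^{2s}$ and $|k|_{(t_1)}^{2s+1}$.
So are the principal symbols of $|\hat\sigma|_s^2$ and $|\hat\phi|_{s+1/2}^2$, regarded as quadratic forms in $\sigma$ and $\phi$.
By G\aa rding's inequality and \eqref{compare}, $I_q(t_1)$ is thus comparable to $|b'(t_1)|_s^2$, up to an error $o(\lambda^{2(s-N)})$.

At time $0$ we have $\chi_0=\mathrm{id}$ and $\psi'=0$, and $\vartheta'$ equals $b'(0)$ up to terms of lower order in $\lambda$.
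On the pair $(\vartheta',0)$ the form $I_q$ has the value
\[
\frac{\mu^2\ep^2}{2\cdot4^N}\,\lambda^{2(s-N)}\Big(\int_\Sp(q\mathsf r)(y,dh)\,f_0^2+o(1)\Big)\approx\ep^2\lambda^{2(s-N)}R^{2s+1/2},
\]
by \eqref{phase} and \eqref{symbols}.
Since $q\lesssim(T|k|)^{2s+1/2}$ and $R\gtrsim T$, replacing $(\vartheta',0)$ by $(\sigma,\phi)(0)$ causes a relative error $O(K\ep)+o(1)$, see \eqref{compare}.
For large $\lambda$ we conclude that
\[
|b'(t_1)|_s\approx\ep\,\lambda^{s-N}R^{s+1/4},\qquad s=5,6,
\]
with constants that depend only on $N$.
By the logarithmic convexity of the Sobolev norms,
\[
|b'(t_1)|_N\ge\frac{|b'(t_1)|_6^{N-5}}{|b'(t_1)|_5^{N-6}}\gtrsim\ep R^{N+1/4}\gtrsim\ep\,T^{N+1/4}.
\]

Comparison with \eqref{topbound} shows that $K\ge c'T^{N+1/4}$, where $c'>0$ depends only on $N$.
Hence, for $K=\frac12c'T^{N+1/4}$, assumption (H) cannot hold along any sequence $\ep\to0$.
This is our second main result.

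\begin{theorem}\label{ThmUpper}
Let $N\ge\max\{N_0,9\}$.
There is $c>0$ with the following property.
For every $T\ge1$ there is $\ep_T>0$ such that for each $\ep\in(0,\ep_T]$ some smooth irrotational solution of \eqref{euler}, \eqref{normalization} satisfies
\[
\|(\zeta,u)(0)\|_N\le\ep\qquad\text{and}\qquad\|(\zeta,u)(t)\|_N\ge c\,T^{N+1/4}\ep
\]
at a time $t\le T/\ep^2$.
\end{theorem}

Some comments on the scope of the two theorems follow.

\medskip

{\sc Remark \ref{SecTime}.1.}
\begin{enumerate}
\item
For a fixed large $K$, consider the supremum of the times up to which all irrotational solutions of initial size $\ep$ remain of size at most $K\ep$.
By the two theorems, it lies between $c\,\ep^{-2}$ and $CK^{4/(4N+1)}\ep^{-2}$ for small $\ep$.
\item
Theorem \ref{ThmUpper} concerns the loss of the bound $O(\ep)$ in $H^N$.
It does not assert that a singularity forms.
We also make no claim that the dependence on $\delta$ in Theorem \ref{ThmLower} is optimal.
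\item
Theorem \ref{ThmLower} applies to slowly rotating figures of equilibrium.
For a Maclaurin spheroid with angular velocity $O(\ep^2)$, perturbations of size $\ep$ with vorticity $O(\ep^2)$ stay of size $\ep$ for a time of order $1/\ep^2$.
\item
For a drop held together by surface tension one has $\omega_l^2=l(l-1)(l+2)$, so that $\omega_8=2\omega_5$ and \eqref{nonres} fails.
For the resonances of that problem we refer to Shao \cite{Shao}.
\hfill$\square$
\end{enumerate}

\section{Appendix}

Here we carry out the two computations used in Section \ref{SecEnergy}.

\begin{proof}[Proof of Lemma \ref{LemTop}]
We use repeatedly that the product maps $H^{s_1}\times H^{s_2}$ to $L^2$, on $B$ and on $\Sp$, if $s_1,s_2\ge0$ and $s_1+s_2>3/2$.
In the sums $\psum$ both subwords have length at most $N-1$.

Applying $\cL^\gamma$ to the first equation of \eqref{mean} gives
\[
\cD Z=\cL^\gamma U-M\cL^\gamma v-\psum\,\cL^\beta M\,\cL^{\beta'}v .
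\]
The last sum is $O(\ep\nu)$ in $L^2(B)$.
It is also $O(\ep\nu)$ in $L^2(\Sp)$, because the traces of $D\xi$ and $v$ lie in $H^{N-1}$ and $H^{N-1/2}$.
In particular $\cD Z=w+O(\nu)$.
From \eqref{DM} we get $\cD A=-A\,DU\,A+Dv\,A$, and hence
\begin{equation}\label{DAZ}
\cD(AZ)-Dv\,AZ=Aw-\cL^\gamma v-A\,\psum\,\cL^\beta M\,\cL^{\beta'}v .
\end{equation}
On $\Sp$ we have $y\cdot\cL^\gamma v=0$, $\cD y=v$, and $Z=O(\ep)$ in $L^2$.
This proves the first equation of \eqref{top2}.
The second holds because $\cL^\gamma p=0$ and $\Gamma=\fa Ay$ on $\Sp$.

If $j$ is the last letter of $\gamma$, then $\det M=1$ gives $\tr(A\cL_jM)=0$.
Applying the remaining letters, we see that $\dv(AZ)=\tr(A\cL^\gamma M)$ is a sum of terms $-\tr(\cL^\beta A\,\cL^{\beta'}M)$ with non-empty $\beta,\beta'$.
This completes \eqref{top3}.

Next we apply $\cL^\gamma$ to $M\Gamma+\nabla p=0$ and use $DZ\,\Gamma=\nabla(Z\cdot\Gamma)-D\Gamma^TZ$.
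The matrix $D\Gamma\,A$ is symmetric, being minus the Hessian of the pressure in $\Omega_t$.
We obtain
\[
\cL^\gamma\Gamma-D\Gamma\,AZ+A\nabla\pi=F,\qquad F=-A\,\psum\,\cL^\beta M\,\cL^{\beta'}\Gamma .
\]
On the other hand, $[\cL^\gamma,\cD]U=O(\ep\nu)$ and $\cD DU=D\cD U-DU\,Dv$.
Together with \eqref{DAZ} this gives
\[
\cD w=\cL^\gamma\cD U-D(\cD U)AZ-DU\,Aw+O(\ep\nu).
\]
Since $\Gamma=\cD U+G$, the first equation of \eqref{top1} follows.

Finally we apply $\cL^\gamma$ to $\tr(DU\,A)=0$.
From $MA=I$ we get
\[
\cL^\gamma A=-A\,DZ\,A-A\,\psum\,\cL^\beta M\,\cL^{\beta'}A,
\]
and from $\dv u=0$ we get $\dv(A\,DU\,AZ)=\tr(DU\,A\,DZ\,A)$.
The terms containing $DZ$ therefore cancel, and $\dv(Aw)$ equals
\[
f=\psum\tr\big(DU\,A\,\cL^\beta M\,\cL^{\beta'}A\big)-\psum\tr\big(D\cL^\beta U\,\cL^{\beta'}A\big).
\]

By Proposition \ref{PropStatic} with $s=N-1/2$, the quantities $Z,\pi,\fg,F\in L^2(B)$ are analytic functions of $(b,m)\in X^{N-1/2}\times PH^{N-1/2}$.
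Here $\fg$ does not depend on $m$, and $F$ vanishes to second order, since $\cL^\beta M$ and $\cL^{\beta'}\Gamma$ vanish at the equilibrium.
The quantities $w,f\in L^2(B)$ are linear in $U\in H^N$, with coefficients that are analytic in $\xi\in H^N$, and $f=0$ for $\xi=0$.
By Proposition \ref{PropStatic}(1) they are thus linear in $(\psi,m)\in H^{N+1/2}\times PH^N$, with coefficients that are analytic in $\vartheta\in H^{N-1/2}$.
Taylor's formula gives the stated expansions, because cubic terms, and quadratic terms containing $m$, are $O(\ep\nu)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{LemRellich}]
Fix $\alpha$ and put $H=\nabla^2\varphi_L$ and $g_j=\cL_j\cL^\alpha\varphi_L$.
The $g_j$ are harmonic, $w_{j\alpha,L}=\nabla g_j$, and
\[
|H|_{W^{1,\infty}}\lesssim|b|_{N-1},\qquad|g_j|_0\lesssim|b|_{N-1},\qquad|\nabla g_j|_0\lesssim|b|_N .
\]
We write $\sim$ for equality up to trilinear terms bounded by $|H|_{W^{1,\infty}}|g_j|_0|g_k|_1$ for some $j,k$.
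Such terms obey the bound required of a removable form.

Harmonic functions satisfy Caccioppoli's inequality $|(1-|y|^2)\nabla g|_0\lesssim|g|_0$.
Hence integrals that contain the factor $1-|y|^2$ are $\sim0$.
The tensor
\[
\nabla g_j\otimes\nabla g_k+\nabla g_k\otimes\nabla g_j-(\nabla g_j\cdot\nabla g_k)I
\]
is divergence-free.
We test it with $(1-|y|^2)V$, where $V$ is linear in $H$ with polynomial coefficients, and obtain the Rellich-type identity
\begin{equation}\label{rellich}
\int_B\big((V\cdot\nabla g_j)(y\cdot\nabla g_k)+(V\cdot\nabla g_k)(y\cdot\nabla g_j)\big)\sim\int_B(V\cdot y)\,\nabla g_j\cdot\nabla g_k .
\end{equation}

Let
\[
\Theta=\sum_jR_j\otimes R_j=|y|^2I-y\otimes y,\qquad V_0=Hy-\tfrac12(y\cdot Hy)y,\qquad \tilde H_{jk}=R_j\cdot HR_k .
\]
The matrix $H-\Theta H\Theta-V_0\otimes y-y\otimes V_0$ is linear in $H$, with polynomial coefficients that vanish for $|y|=1$.
So \eqref{rellich} with $V=V_0$ gives
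\[
\sum_i\int_B\nabla g_i\cdot H\nabla g_i\sim\sum_{i,j,k}\int_B\tilde H_{jk}\,\cL_jg_i\,\cL_kg_i+\sum_i\int_B(V_0\cdot y)|\nabla g_i|^2 .
\]
The difference $\cL_jg_i-\cL_ig_j$ is zero or, up to sign, one of $g_1,g_2,g_3$.
We may therefore replace $\sum_i\cL_jg_i\,\cL_kg_i$ by
\[
\sum_i\cL_ig_j\,\cL_ig_k=|y|^2\nabla g_j\cdot\nabla g_k-(y\cdot\nabla g_j)(y\cdot\nabla g_k).
\]
By \eqref{rellich} with $V=\tilde H_{jk}y$, this may in turn be replaced by $\frac12|y|^2\nabla g_j\cdot\nabla g_k$.
Summing over $\alpha$, we obtain the lemma with the coefficient
\[
d_{jk}=-\tfrac12|y|^2\tilde H_{jk}-(V_0\cdot y)\,\delta_{jk},
\]
since both sides of the asserted relation are invariant under rotations.
\end{proof}

\end{document}
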